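\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\bP{\bar{\mathbb{P}}}
\def\bE{\bar{\mathbb{E}}}
\def\F{\mathcal{F}}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\d{\mathrm{d}}
\def\ch{\mathbf{1}}
\def\ee{\varepsilon}
\def\div{\mathrm{div}}
\def\tr{\mathrm{tr}}
\def\Lip{\mathrm{Lip}}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title{\bf Well-posedness and approximate differentiability of stochastic flows with BV drift and Sobolev diffusion coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

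\begin{document}
\maketitle

\begin{abstract}
We study possibly degenerate It\^o SDEs with drift in $L^1_tBV_{loc}$ and diffusion coefficient in $L^2_tW^{1,2}_{loc}$. Flows that do not concentrate mass are shown to be unique, stable, and bi-Lipschitz outside sets of small measure, with no assumption on the divergence. They exist under a one-sided condition on the Jacobian. We deduce the well-posedness of triangular systems with partially BV drift, the almost sure approximate differentiability of the flow, and a stochastic version of the Crippa--De Lellis estimate.
\end{abstract}

\section{Introduction}

The subject of this paper is the It\^o equation
\begin{equation}\label{SDE}
\d X_t=\sigma_t(X_t)\,\d B_t+b_t(X_t)\,\d t,\quad X_0=x\in\R^n,
\end{equation}
where $B$ is an $m$-dimensional Brownian motion and the coefficients are only weakly differentiable in space. No ellipticity is assumed, so ODEs are included. One therefore looks for a flow which is defined for almost every $x$ and does not concentrate mass.

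For ODEs, this theory was created by DiPerna and Lions \cite{DL} for Sobolev fields, and extended by Ambrosio \cite{Am} to BV fields with absolutely continuous divergence. Bianchini and Bonicatto \cite{BB} reached nearly incompressible BV fields, and \cite{ABRV} replaces near incompressibility by a one-sided condition. Lagrangian proofs were given in \cite{CDL,HL,Ng}, and fields with a triangular structure were studied in \cite{LL,Le}. For SDEs with Sobolev coefficients, flows were constructed in \cite{Z10,FLT,Z13}. Champagnat and Jabin \cite{CJ} allow $\sigma\in W^{1,2}$ and $b\in W^{1,1}$, given bounds on the law of the solution. As far as we know, flows of degenerate equations with BV drift have been obtained only when $\sigma$ is constant \cite{Z10} or of class $C_b^{3+\delta}$ \cite{LiLuo}.

Less is known about the dependence on $x$. The flow of a $W^{1,q}$ field, $q>1$, has the Lusin--Lipschitz property: it is Lipschitz outside a set of small measure, and hence approximately differentiable \cite{ALM,CDL}. For BV fields this is known in the planar, autonomous, divergence-free case \cite{BM}. In general one has differentiability in measure \cite{LL,BDN}, which is strictly weaker \cite{AM}. For SDEs, Sobolev regularity of the flow is known for Lipschitz coefficients \cite{BH} and for non-degenerate noise (see e.g.\ \cite{XZ}). Approximate differentiability for a $W^{1,1}$ drift and $C_b^{3+\delta}$ noise is stated in \cite[Section 5]{LiLuo}; we do not use that result.

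Our starting point is the paper of Luo \cite{Luo} on triangular systems
\begin{equation}\label{tri}
\begin{cases}
\d X_{1,t}=\sigma_1(X_{1,t})\,\d B_t+b_1(X_{1,t})\,\d t,\\
\d X_{2,t}=\sigma_2(X_{1,t},X_{2,t})\,\d B_t+b_2(X_{1,t},X_{2,t})\,\d t.
\end{cases}
\end{equation}
Luo proves existence, uniqueness and stability when $\sigma_i$ is $W^{1,2q}$ and $b_i$ is $W^{1,q}$ in the variable $x_i$, with $q>1$, and when $[\div_{x_i}b_i]^-$, $|\nabla_{x_i}\sigma_i|^2$ and certain growth ratios are exponentially integrable. If $|\nabla b|$ is exponentially integrable too, it follows that the flow of \eqref{SDE} is differentiable in measure. Approximate differentiability is left open in the introduction of \cite{Luo}.

We settle this question and go to the endpoint of the regularity scale. Assume only
$$\sigma\in L^2_tW^{1,2}_{loc},\qquad b\in L^1_tBV_{loc}.$$
Then non-concentrating flows are unique, stable, and bi-Lipschitz outside sets of small measure (Theorem \ref{main}). The divergence of $b$ may have a singular part of either sign, and the coefficients may be random. The exponent $2$ cannot be lowered (Example \ref{example}). When $\sigma=0$, uniqueness and stability are essentially those of \cite{BB,ABRV}, but the Lusin--Lipschitz property appears to be new even then.

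The method of \cite{CDL} would require a bound on a supremum, over all scales, of stochastic integrals. We avoid it as follows. On a short time interval, the flow restricted to the surviving trajectories is extended to an adapted bi-Lipschitz map $F_t$ of $\R^n$. Then $\int\sigma_t\circ F_t\,\d B_t$ is a martingale with values in $W^{1,2}_{loc}$, and one maximal function of its gradient controls all scales. A trajectory is discarded when this maximal function becomes large. Several ingredients are borrowed: maximal functions from \cite{CDL}, the anisotropic use of Alberti's theorem \cite{Al} from \cite{Bo,Am}, and from \cite{BB} the idea that a singular divergence gives rise to an almost one-dimensional monotone dynamics.

Section 2 contains the main theorem and its proof. Existence, which does need a condition on the divergence, is proved in Section 3. In Section 4 we extend the well-posedness theorem of \cite{Luo} to partially BV drifts and $q=1$. Section 5 deals with approximate differentiability and quantitative estimates. Auxiliary inequalities are collected in the appendix.

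\section{The It\^o SDE with BV drift}

Fix $T>0$ and a filtered probability space $(\Omega,\F,\F_t,\P)$ satisfying the usual conditions, on which $B$ is a Brownian motion. The coefficients are functions of $(\omega,t,z)$, measurable for the product of the predictable and Borel $\sigma$-fields. We write $Db=\nabla b\,\d z+D^sb$ for the Lebesgue decomposition, $\|\nu\|$ for the total mass of a measure, and $B(z,r)$, $B(r)=B(0,r)$ for balls. The reference probability measure is
$$\d\mu=e^{\lambda}\,\d x,\qquad \lambda(x)=\mathrm{const}-\alpha\log(1+|x|^2),\quad\alpha>n/2.$$

It is useful to index solutions by an arbitrary probability space $(E,\mathcal E,\m)$ of \emph{labels}. We work on $\Omega\times E$, with the measure $\bP=\P\times\m$ and the completion $\bar\F_t$ of $\F_t\otimes\mathcal E$. Stopping times take values in $[0,T]\cup\{\infty\}$. Two labels $x,y$ are always compared at the same $\omega$, and we put
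$$\xi_t=X_t(x)-X_t(y).$$

\begin{definition}\label{def}
A \emph{family of solutions} is a continuous adapted process $X$ on $\Omega\times E$ which solves the equation in \eqref{SDE} with some initial value $X_0$. It is a \emph{flow} if $(E,\m)=(\R^n,\mu)$ and $X_0(x)=x$.

The family is \emph{regular} if for every $\ee>0$ there are $\Lambda<\infty$ and a measurable $G\subset\Omega\times E$ with $\bP(G^c)\le\ee$, such that $\sup_t|X_t|\le\Lambda$ on $G$ and, for every $t$,
$$(X_t)_\#(\ch_G\,\m)\le\Lambda\,\d z\quad\mbox{almost surely}.$$
A sequence of families is \emph{uniformly regular} if, for each $\ee$, the same $\Lambda$ serves for all but finitely many of them.
\end{definition}

The only assumption of this section is
\begin{itemize}
\item[(C1)] almost surely, $\int_0^T\big(\|\sigma_t\|^2_{W^{1,2}(B(R))}+\|b_t\|_{BV(B(R))}\big)\d t<\infty$ for every $R$.
\end{itemize}

\begin{remark}\label{rem}
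(i) The regular Lagrangian flows of \cite{Am} are regular in this sense.

(ii) Let $f,f^k\ge0$ be random functions. If $X$ is regular and $\int_0^T\!\int_{B(R)}f<\infty$ a.s.\ for all $R$, then $\int_0^Tf_t(X_t)\,\d t<\infty$ a.e. If $(X^k)$ is uniformly regular and $\int_0^T\!\int_{B(R)}f^k\to0$ in probability for all $R$, then $\int_0^Tf^k_t(X^k_t)\,\d t\to0$ in measure.

(iii) The set $G$ can be replaced by a stopping time. Put $\theta_t=\bP(G\,|\,\bar\F_t)$, and let $\tau$ be the first time at which $\theta_t<1/2$ or $|X_t|>\Lambda$. Doob's inequality gives $\bP(\tau\le T)\le3\ee$. Conditioning on $\F_t$ gives $(X_t)_\#(\theta_t\m)\le\Lambda\,\d z$, hence $(X_t)_\#(\ch_{\{t<\tau\}}\m)\le2\Lambda\,\d z$.
\end{remark}

\begin{theorem}\label{main}
Assume {\rm(C1)}.
\begin{itemize}
\item[\rm(i)] {\rm(Lusin--Lipschitz property)} Let $X$ be a regular family and $\ee>0$. There are $K<\infty$ and a measurable set $G$ with $\bP(G^c)\le\ee$ such that
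$$K^{-1}|X_0(x)-X_0(y)|\le|X_t(x)-X_t(y)|\le K|X_0(x)-X_0(y)|$$
for all $t\in[0,T]$ and all $(\omega,x),(\omega,y)\in G$.
\item[\rm(ii)] {\rm(Uniqueness)} Two regular families with the same initial value coincide.
\item[\rm(iii)] {\rm(Stability)} Suppose that $\int_0^T\!\int_{B(R)}(|\sigma^k-\sigma|^2+|b^k-b|)\to0$ in probability for every $R$. Let $X^k$ be uniformly regular families for the coefficients $\sigma^k,b^k$, with a common initial value. Then $X^k$ converges in measure, uniformly in $t$, to a regular family for $\sigma,b$.
\end{itemize}
\end{theorem}

The proof rests on an estimate on a short interval $W=[s,s+\Delta]$. A triple $(X,\tau,Z)$, consisting of two continuous adapted processes and a stopping time, is called \emph{admissible} on $W$ with constant $\Lambda$ if
\begin{align}
&X_t=X_s+\int_s^t\sigma_u(X_u)\,\d B_u+\int_s^tb_u(X_u)\,\d u+Z_t\quad\mbox{for }t\in W,\ t\le\tau,\label{adm1}\\
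&(X_t)_\#(\ch_{\{t<\tau\}}\m)\le\Lambda\,\d z\quad\mbox{a.s., for every }t\in W.\label{adm2}
\end{align}
We use the maximal function $M$, the potentials $I_\rho$ and the convex function $\Phi_\Delta(a)\asymp\min(a,\Delta^{\gamma-1}a^\gamma)$ defined in the appendix. The exponent $\gamma\ge2$ is fixed.

\begin{lemma}[Short-time estimate]\label{key}
Assume {\rm(C1)}, and suppose that on $W$, with a fixed sign,
$$Db_t=\pm\,\pi_t\,e_1\otimes e_1+\beta_t+S_t\,\d z,$$
where the measure $\pi_t\ge0$, the matrix-valued measure $\beta_t$ and the function $S_t$ are predictable. Put
$$\Pi=\E\int_W\|\pi_t\|\,\d t,\qquad
\mathcal C=\E\int_W\Big(\|\beta_t\|+\int_{\R^n}\Phi_\Delta\big(|S_t|+|\nabla\sigma_t|^2\big)\d z\Big)\d t.$$
For $L\ge2$ there are $c_L,C_L>0$ with the following property. Let $\delta>0$, and let $(X,\tau,Z)$ be admissible with $|Z|\le c_L\delta$ up to time $\tau$. Then there is a measurable $G\subset\{\tau>s+\Delta\}$ such that
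\begin{equation}\label{loss}
\bP\big(\{\tau>s+\Delta\}\setminus G\big)\le C\Lambda L^{-1/(2n)}\Pi+C_L\Lambda\,\mathcal C+\delta
\end{equation}
and, for all $t\in W$ and $(\omega,x),(\omega,y)\in G$,
\begin{equation}\label{ratio}
\frac1{6L}\le\frac{|\xi_t|+\delta}{|\xi_s|+\delta}\le6L.
\end{equation}
Here $C$ depends only on $n$, and $c_L,C_L$ only on $n,m,\gamma,L$.
\end{lemma}

\begin{proof}
We may assume $\Pi+\mathcal C<\infty$. Write $z=(z^1,z')\in\R\times\R^{n-1}$ and
$$\hat x=X_s(x),\quad r_t=|\xi_t|+\delta,\quad r=r_s,\quad\nu_t=|\beta_t|+|S_t|\,\d z.$$
We first choose a small dimensional constant $\kappa\le1/6$, and then a small $c_L$. In Steps 1--5 the constants $C_L$ do not depend on $c_L$. Null sets of $\Omega\times E$ are discarded without mention. In particular, by \eqref{adm2}, $X_t$ is a Lebesgue point of $\sigma_t$ and $b_t$ for a.e.\ $t<\tau$.

\medskip
\emph{Step 1: an extension.} Call a pair $(p,q)$ of measurable maps from $A\subset E$ to $\R^n$ \emph{ordered} if, for all $x,y\in A$, the quantities $u=p(x)-p(y)$, $v=q(x)-q(y)$ and $\rho=|u|+\delta$ satisfy
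\begin{equation}\label{ord}
|v'-u'|\le\kappa\rho/L,\qquad u^1\le(v^1)^++\kappa\rho,\qquad|v^1|\le L\rho.
\end{equation}
Exchanging $x$ and $y$, we see that $|u|\le|v|+2\kappa\rho$. Hence
\begin{equation}\label{ord2}
\rho/2\le|v|+\delta\le2L\rho.
\end{equation}
The function $h(v)=2(v^1)^+-\frac1{2L}(v^1)^-+|v'|$ is sublinear, and we claim that $u^1\le h(v)+\delta$. If $v^1\ge0$, this follows from $u^1\le v^1+2\kappa(|v|+\delta)$. If $v^1<0$, then $u^1\le\kappa\rho$, so $|u^1|\le2\kappa\rho-u^1$. Inserting this in $\rho\le|u^1|+|v'|+\kappa\rho+\delta$ gives $u^1+\rho/2\le|v'|+\delta$. Since $|v^1|/(2L)\le\rho/2$, the claim follows.

If $\m(A)>0$, define $\Psi:\R^n\to\R^n$ by McShane's formulas
\begin{align*}
\Psi^1(z)&=\essinf_{y\in A}\big\{p^1(y)+h(z-q(y))\big\},\\
\Psi^i(z)&=z^i+\essinf_{y\in A}\big\{p^i(y)-q^i(y)+2\kappa L^{-1}|z-q(y)|\big\},\quad i\ge2.
\end{align*}
Otherwise let $\Psi$ be the identity. Almost every $(p(x),q(x))$ lies in the support of the law of $(p,q)$ on $A$. So the claim, \eqref{ord} and \eqref{ord2} give
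$$|\Psi(q(x))-p(x)|\le C\delta\quad\mbox{for a.e. }x\in A.$$
Since $\Psi^1(z)-\Psi^1(w)\le h(z-w)$, the function $\Psi^1$ is $1$-Lipschitz in $z'$ and increases in $z^1$ with slope in $[1/(2L),2]$. Thus $z\mapsto(\Psi^1(z),z')$ has a $CL$-Lipschitz inverse. Moreover $\Psi'(z)-z'$ is $C\kappa/L$-Lipschitz. For small $\kappa$ it follows that $\Psi$ is a homeomorphism with $\Lip\,\Psi\le C$ and $\Lip\,\Psi^{-1}\le CL$.

\medskip
\emph{Step 2: the construction.} Take a partition $s=t_0<\dots<t_l=s+\Delta$ so fine that, outside a set of measure $\delta$, $X$ oscillates by at most $\delta$ on each subinterval. We construct
$$\{\tau>s\}=A_0\supset A_1\supset\dots\supset A_l=G,\qquad A_k\in\bar\F_{t_k},$$
so that on each section $A_k(\omega)$ the pair $(X_s,X_{t_k})$ is ordered if the sign is $+$, and the pair $(X_{t_k},X_s)$ is ordered if the sign is $-$.

Given $A_k$, let $\Psi$ be the corresponding map of Step 1. It is $\F_{t_k}$-measurable by Fubini's theorem. For $t\in(t_k,t_{k+1}]$ put $\Gamma_t=\Psi$ if the sign is $+$ and $\Gamma_t=\Psi^{-1}$ if it is $-$. Let $F_t=\Gamma_t^{-1}$. With a standard mollifier $\chi_\delta$ supported in $B(\delta)$, the following objects are now defined up to time $t_{k+1}$:
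\begin{gather*}
\tilde\sigma_t=(\sigma_t\circ F_t)*\chi_\delta,\qquad V_t(z)=\int_s^t\tilde\sigma_u(z)\,\d B_u,\qquad v_t(z)=\sup_{u\le t}|\nabla V_u(z)|,\\
\hat\pi_t=\int_s^t(\Gamma_u)_\#\pi_u\,\d u,\qquad\hat\nu_t=\int_s^t(\Gamma_u)_\#\nu_u\,\d u,\\
D_t=\delta+\sup_{s<u\le t}|X_u-F_u(\hat x)|,\qquad
N_t=\int_s^t\ch_{\{u\le\tau\}}\frac{\sigma_u(X_u)-\tilde\sigma_u(\hat x)}{D_u}\,\d B_u.
\end{gather*}
We take the version of $V$ which is smooth in $z$. The process $D$ is increasing, so integration by parts in $\int D\,\d N$ gives, for $t\le\tau$,
\begin{equation}\label{lin}
\Big|X_t-\hat x-V_t(\hat x)-\int_s^tb_u(X_u)\,\d u\Big|\le2D_t\sup_{u\le t}|N_u|+c_L\delta.
\end{equation}
Let $A'_{k+1}$ be the part of $A_k\cap\{\tau>t_{k+1}\}$ where $X$ oscillates by at most $\delta$ on $[t_k,t_{k+1}]$ and where, at $t=t_{k+1}$,
\begin{equation}\label{small}
Mv_t(\hat x)+\sup_{u\le t}|N_u|+M\hat\nu_t(\hat x)+\frac1\delta\int_s^tI_\delta\nu_u(X_u)\,\d u\le c_L.
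\end{equation}
The set $A_{k+1}\subset A'_{k+1}$ is defined in Steps 4 and 5. Once the construction is complete, we call a label \emph{tame} if $\tau>s+\Delta$ and \eqref{small} holds at $t=s+\Delta$, hence at all earlier times.

\medskip
\emph{Step 3: estimates for both signs.} Let $x,y\in A'_{k+1}(\omega)$ and $t\le t_{k+1}$. By Step 1 and the bound on the oscillation, \eqref{ratio} holds, and $D_t+|\Gamma_t(X_t(x))-\hat x|\le CL\delta$. If $|w-X_u(x)|\ge\delta$, then $|\Gamma_u(w)-\hat x|\le CL|w-X_u(x)|$. Therefore
$$I_\rho\nu_u(X_u(x))\le I_\delta\nu_u(X_u(x))+C_L\,I_{CL\rho}\big((\Gamma_u)_\#\nu_u\big)(\hat x).$$
Integrating in time and using \eqref{small}, we get
\begin{equation}\label{pot}
\int_s^tI_\rho\nu_u(X_u(x))\,\d u\le C_Lc_L\,\rho\quad\mbox{for all }\rho\ge\delta.
\end{equation}
By Lemma \ref{BV}(i), $|V_t(\hat x)-V_t(\hat y)|\le Cc_L|\hat x-\hat y|$. So \eqref{lin} yields
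\begin{equation}\label{two}
\Big|\xi_t-\xi_s-\int_s^t\big[b_u(X_u(x))-b_u(X_u(y))\big]\d u\Big|\le C_Lc_L\,r.
\end{equation}
Put $\epsilon=\kappa/(6L^2)$. Since $|Db'|\le\nu$, Lemma \ref{BV}(i) and \eqref{pot} with $\rho=12Lr$ give, for small $c_L$,
\begin{equation}\label{T1}
|\xi'_t-\xi'_s|\le\epsilon r.
\end{equation}
Next consider an interval $[u_1,u_2]$ on which $\xi^1\ge\epsilon r/2$. Lemma \ref{BV}(iii), applied to $\pm b^1$, together with \eqref{pot} and \eqref{two}, shows that
$$\pm(\xi^1_{u_2}-\xi^1_{u_1})\ge-C_Lc_Lr\ge-\epsilon r/4.$$
If the sign is $+$ and $\xi_s^1>\epsilon r$, then $\xi^1$ can never descend to $\epsilon r/2$. If the sign is $-$, we start from the last time at which $\xi^1\le\epsilon r/2$, or from $s$ if there is none. We obtain
\begin{equation}\label{T2}
\xi^1_s\le(\xi^1_t)^++\epsilon r\quad(\mbox{sign }+),\qquad
\xi^1_t\le(\xi^1_s)^++\epsilon r\quad(\mbox{sign }-).
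\end{equation}
As $\epsilon r\le\kappa\min(r,r_t)/L$, the first two conditions in \eqref{ord} hold at time $t_{k+1}$ for either sign. It remains to secure the third.

\medskip
\emph{Step 4: the sign $+$.} Let $A_{k+1}$ be the part of $A'_{k+1}$ where, at $t=t_{k+1}$,
\begin{equation}\label{big}
M\hat\pi_t(\hat x)+\frac1\delta\int_s^tI_\delta\pi_u(X_u)\,\d u\le\kappa L.
\end{equation}
Take $x,y\in A_{k+1}(\omega)$, and write $p=X_u(x)$, $q=X_u(y)$. Now $\Lip\,\Gamma_u\le C$ and $|\Gamma_u(p)-\hat x|\le C\delta$. So the proof of \eqref{pot} gives $\int_s^tI_{2r}\pi_u(p)\,\d u\le C\kappa Lr$, and the same holds for $q$.

We claim that $\Gamma_u$ maps the tube $\mathcal T_u=[p,q]+B(2r)$ into $B(\hat x,Cr)$. Let $w\in[p,q]$. Then $|w'-p'|+|w'-q'|\le Cr$, and $w^1$ lies between $p^1$ and $q^1$. By monotonicity, $\Gamma^1_u(w)$ lies within $Cr$ of the interval between $\Gamma_u^1(p)$ and $\Gamma_u^1(q)$. Also
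$$|\Gamma_u'(w)-\Gamma_u'(p)|\le|w'-p'|+C\kappa L^{-1}|w-p|\le Cr.$$
Since $\Gamma_u(p)$ and $\Gamma_u(q)$ lie in $B(\hat x,Cr)$, the claim follows.

By Lemma \ref{BV}(i),(ii),
$$|b^1_u(p)-b^1_u(q)|\le C\big(I_{2r}|Db_u|(p)+I_{2r}|Db_u|(q)+r^{1-n}|Db_u|(\mathcal T_u)\big).$$
The time integral of the last term is at most $Cr(M\hat\pi_t+M\hat\nu_t)(\hat x)$. With \eqref{two} we find $|\xi_t^1|\le r+C\kappa Lr+C_Lc_Lr\le Lr$, provided that $\kappa$ and then $c_L$ are small. This is the third condition in \eqref{ord}.

The left side of \eqref{big} increases with $t$, and $\E\|\hat\pi_{s+\Delta}\|=\Pi$. By \eqref{adm2}, the weak-type inequality and Markov's inequality, the labels with $\tau>s+\Delta$ that are removed in this step have total measure at most $C\Lambda\Pi/L$.

\medskip
\emph{Step 5: the sign $-$.} Let $t=t_{k+1}$. Call a pair $x,y\in A'_{k+1}(\omega)$ \emph{collapsed} if $|\xi^1_s|>Lr_t$. To obtain $A_{k+1}$, remove every $x$ whose collapsed partners form a set of positive measure. Collapse is an open condition on the values of $(X_s,X_t)$. Hence, after discarding a null set, no collapsed pair remains and \eqref{ord} holds. We must bound the mass removed.

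For a collapsed pair put $\rho=|\xi^1_s|$ and $a=\rho/L$, so that $|\xi_t|+\delta<a$. By \eqref{T1} and \eqref{T2}, $|\xi'_u|\le3a$ and $|\xi^1_u|\le2\rho$ for $u\le t$. Associate with the pair the open box
$$\mathsf R=\big\{z:\ \mathrm{dist}(z^1,[\hat x^1,\hat y^1])<a,\ |z^i-\hat x^i|<a\mbox{ for }i\ge2\big\}.$$
It contains $\hat x$, and $|\mathsf R|\asymp La^n$. Let $f\le\Lambda$ be the density of the image under $X_s$ of $\m$ restricted to the tame labels. We prove that
\begin{equation}\label{box}
|\mathsf R|\le C\hat\pi_t(C\mathsf R)\qquad\mbox{and}\qquad\int_{\mathsf R}f\,\d z\le C\Lambda|\mathsf R|/L,
\end{equation}
where $C\mathsf R$ is a concentric dilate. Assume $\xi^1_s>0$, the other case being symmetric.

For the first inequality, write $p=X_u(x)$, $q=X_u(y)$ and $\mathcal T_u=[p,q]+B(3a)$. The curve $F_u([\hat x,\hat y])$ joins $B(p,Ca)$ to $B(q,Ca)$, and its last $n-1$ coordinates stay within $Ca$ of $p'$. So every point of $\mathcal T_u$ is within $Ca$ of this curve. Hence each $z\in\Gamma_u(\mathcal T_u)$ satisfies $|z-\hat x|\le C\rho$, and then
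$$|z'-\hat x'|\le|F'_u(z)-F'_u(\hat x)|+C\kappa L^{-1}|z-\hat x|\le Ca.$$
Thus $\Gamma_u(\mathcal T_u)\subset C\mathsf R$. Apply Lemma \ref{BV}(iii) to $-b^1_u$, comparing its values at $p$ and $q$ with its means on $B(p+ae_1,a)$ and $B(q-ae_1,a)$. Then use Lemma \ref{BV}(ii). This gives
$$b^1_u(q)-b^1_u(p)\le Ca^{1-n}(\pi_u+\nu_u)(\mathcal T_u)+CI_{4a}\nu_u(p)+CI_{4a}\nu_u(q).$$
Integrating, and using \eqref{small}, \eqref{pot} and \eqref{two}, we get
$$\rho/2\le\xi^1_s-\xi^1_t\le Ca^{1-n}\hat\pi_t(C\mathsf R)+C_Lc_L\rho.$$
The first inequality in \eqref{box} follows.

For the second, we show that most labels starting in $\mathsf R$ are trapped between $x$ and $y$. Let $w$ be a tame label with $\hat w\in\mathsf R$; it need not belong to $A_k$. Let $\vartheta$ be the first time at which $|X_u(w)-X_u(x)|=(n+6)\rho$, and put
$$J(w)=\int_s^{\vartheta\wedge t}I_{2(n+12)\rho}\,\nu_u(X_u(w))\,\d u.$$
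By \eqref{adm2}, the integral of $J$ over all such $w$ is at most
$$C\Lambda\rho\int_s^t\nu_u\big(B(X_u(x),C\rho)\big)\d u\le C\Lambda\rho\,\hat\nu_t\big(B(\hat x,CL\rho)\big)\le C_L\Lambda c_L\rho^{n+1}.$$
So, for small $c_L$, those $w$ with $J(w)>\sqrt{c_L}\,\rho$ have mass at most $\Lambda a^n$.

Suppose now that $J(w)\le\sqrt{c_L}\,\rho$. Up to time $\vartheta\wedge t$ we have $D_u(w)\le C\rho$, because $F_u(\hat w)$ is within $C\rho$ of $X_u(x)$. By \eqref{lin} and \eqref{small}, the estimate \eqref{two} then holds for the pairs $(w,x)$ and $(y,w)$, with $\rho$ in place of $r$. We repeat the proofs of \eqref{T1} and \eqref{T2} for these pairs, with threshold $a$, using the bound on $J(w)$ in place of \eqref{pot} for $w$. All errors are at most $C_L\sqrt{c_L}\,\rho\le a$. Hence, for $u\le\vartheta\wedge t$,
$$|X'_u(w)-X'_u(x)|\le(n+1)a,\qquad X^1_u(y)-2a\le X_u^1(w)\le X^1_u(x)+2a.$$
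This forces $\vartheta>t$, and then $|X_t(w)-X_t(x)|\le Ca$. By \eqref{adm2} at time $t$, these labels have mass at most $C\Lambda a^n$. This proves \eqref{box}.

Let $U$ be the union of the boxes of all collapsed pairs, over all $k$. The boxes are homothetic, so Vitali's lemma and \eqref{box} give $|U|\le C\|\hat\pi_{s+\Delta}\|$. The set $U_0=U\cap\{f\le\Lambda L^{-1/2}\}$ satisfies $|\mathsf R\setminus U_0|\le CL^{-1/2}|\mathsf R|$ for every box. By Lemma \ref{Sol},
$$\int_Uf\,\d z\le\Lambda L^{-1/2}|U|+\Lambda|U\setminus U_0|\le C\Lambda L^{-1/(2n)}\|\hat\pi_{s+\Delta}\|.$$
Every label removed in this step starts in $U$. So the tame ones among them have $\bP$-measure at most $C\Lambda L^{-1/(2n)}\Pi$.

\medskip
\emph{Step 6: most labels are tame.} We show that \eqref{small} fails at $t=s+\Delta$, with $\tau>s+\Delta$, on a set of measure at most $C_L\Lambda\mathcal C$. This will prove \eqref{loss}.

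The contributions of $\beta$ are bounded as those of $\pi$ were in Step 4. The part of $\hat\nu_{s+\Delta}$ coming from $S$ has density at most $C_L\int_W|S_u|\circ F_u\,\d u$. For fixed $z$, $\nabla V_t(z)$ is a stochastic integral with integrand bounded by $C_L(|\nabla\sigma_u|\circ F_u)*\chi_\delta(z)$. Apply Lemma \ref{Ito} for each $z$, then Jensen's inequality and the change of variables $F_u$. If $g$ denotes that density or $v_{s+\Delta}$, we obtain
$$\E\int_{\R^n}(g-c_L/20)^+\,\d z\le C_L\,\mathcal C.$$
By \eqref{weak} and by \eqref{adm2} at time $s$, this handles the two maximal functions in \eqref{small}.

The function $\delta^{-1}I_\delta|S_u|$ is a multiple of an average of $|S_u|$. So its contribution is handled by Lemma \ref{Ito}, Jensen's inequality and \eqref{adm2}.

Finally, $\tilde\sigma_u(\hat x)$ is an average of $\sigma_u$ over $B(F_u(\hat x),CL\delta)$ with density at most $C_L\delta^{-n}$. By Lemma \ref{BV}(i), the integrand of $N$ is therefore at most
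$$C_L\ch_{\{u\le\tau\}}\big(M|\nabla\sigma_u|(X_u)+M|\nabla\sigma_u|(F_u(\hat x))\big).$$
By \eqref{adm2} at time $s$, the image of $\ch_{\{s<\tau\}}\m$ under $x\mapsto F_u(\hat x)$ has density at most $C_L\Lambda$. Lemma \ref{Ito}, \eqref{adm2} and \eqref{orlicz} now give the required bound for $N$.
\end{proof}

The next step is to choose coordinates in which $\beta$ is small, and to join the intervals.

\begin{proposition}\label{global}
Assume {\rm(C1)} and let $\ee,\Lambda>0$. There is $K<\infty$ such that, for every sufficiently small $\delta>0$, there is $\eta>0$ with the following property. Let $(X,\tau,Z)$ be admissible on $[0,T]$ with constant $\Lambda$, on any label space, and let $|X_t|\le\Lambda$ and $|Z_t|\le\eta$ for $t<\tau$. Then there is a measurable set $G$ with $\bP(G^c)\le\bP(\tau\le T)+\ee$ on which
$$K^{-1}\le\frac{|\xi_t|+\delta}{|\xi_0|+\delta}\le K\quad\mbox{for all }t\in[0,T].$$
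\end{proposition}

\begin{proof}
It suffices to obtain $C\ee$ in place of $\ee$, with $C$ dimensional. Multiply the coefficients by a cut-off equal to $1$ on $B(\Lambda)$, and stop them at a stopping time on $\Omega$ which is finite with probability at most $\ee$. In this way we may assume that they have compact support in $z$ and that the integral in (C1) is bounded.

\emph{Step 1: coordinates.} Write $D^sb_t=A\,|D^sb_t|$, and consider the finite measure $\n=\P(\d\omega)\,\d t\,|D^sb_t|(\d z)$. By Alberti's theorem \cite{Al}, $A$ has rank one $\n$-a.e. For $|\det P|=1$ and $\varsigma=\pm1$, put
$$g_{P,\varsigma}(A)=\big|PAP^{-1}-\varsigma(\varsigma\,\tr A)^+e_1\otimes e_1\big|.$$
A rank-one matrix is conjugate to $(\tr A)\,e_1\otimes e_1$ if its trace is nonzero, and to arbitrarily small matrices otherwise. So $\inf_{P,\varsigma}g_{P,\varsigma}(A)=0$.

Fix $L\geq2$ with $\Lambda L^{-1/(2n)}\|\n\|\le\ee$. By dominated convergence there is a finite list of pairs $(P,\varsigma)$ such that, with the minimum taken over the list,
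$$\int\min g_{P,\varsigma}(A)\,\d\n\le\ee/(\Lambda C_L).$$
Approximate $A$ in $L^1(\n)$ by a finite sum $\tilde A$ of functions $\ch_O(\omega)\ch_{(u_1,u_2]}(t)\varphi(z)$, where $u_1,u_2$ are dyadic multiples of $T$, $O\in\F_{u_1}$, and $\varphi$ is continuous with compact support.

Tile $\R^n$ by cubes $Q$ of side $\ell$. Divide $[0,T]$ into dyadic intervals $W=[s,s+\Delta]$, so short that $\tilde A$ does not depend on $t$ inside them. For each $W$ and $Q$, select the first pair in the list which minimizes $g_{P,\varsigma}(\tilde A)$ at the centre of $Q$. This choice is $\F_s$-measurable. The finitely many functions $g_{P,\varsigma}$ are Lipschitz. So if $\tilde A$ is close to $A$ and $\ell$ is small, then, uniformly in $\Delta$,
\begin{equation}\label{coord}
\sum_{W,Q}\int_{\Omega\times W\times7Q}g_{P,\varsigma}(A)\,\d\n\le C\ee/(\Lambda C_L).
\end{equation}

\emph{Step 2: application of Lemma \ref{key}.} Let $\psi_Q$ be a smooth cut-off equal to $1$ on $5Q$ and supported in $7Q$. Fix $W$, a cube $Q$ with $3Q$ meeting the closure of $B(\Lambda)$, and a pair $(P,\varsigma)$. Let $O\in\F_s$ be the event that this pair is selected. We apply Lemma \ref{key}, with sign $\varsigma$, to the process $PX$ and the coefficients
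$$\ch_O\,P(\psi_Q\sigma_t)(P^{-1}z),\qquad\ch_O\,P(\psi_Qb_t)(P^{-1}z).$$
As stopping time we take $\tau\wedge\tau'$. Here $\tau'$ is the first time after $s$ at which $X$ leaves the interior of $5Q$ if $O$ occurs and $X_s\in3Q$, and $\tau'=s$ otherwise. For $\pi_t$ we take the image under $P$ of $\ch_O\psi_Q(\varsigma\,\tr A)^+|D^sb_t|$. Then $\beta_t$ is the rest of the singular part, and $S_t$ is the absolutely continuous part.

Put $H=|b|+|\nabla b|+|\sigma|^2+|\nabla\sigma|^2$. By \eqref{coord}, the sum of all the bounds \eqref{loss} is at most
$$C\ee+C'\,\E\int_0^T\!\!\int_{\R^n}\Phi_\Delta(H)\,\d z\,\d t+C''\delta,$$
where $C'$ does not depend on $\Delta$, and $C''$ does not depend on $\delta$. Suppose $\eta\le\ell/16$. By Lemma \ref{Ito} and \eqref{adm2}, a term like the middle one also bounds the measure of the set where $\tau>T$ and $\sup_W|X_t-X_s|>\ell/4$ for some $W$. This term tends to $0$ with $\Delta$, by dominated convergence. We fix $\Delta$ so that it is below $\ee$. Then we take $\delta$ small, and $\eta$ so small that the lemma applies.

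\emph{Step 3: conclusion.} Let $G$ be what remains of $\{\tau>T\}$ after removing all these sets. Take two labels in $G(\omega)$ and an interval $W$. If $|\xi_s|>\ell$, then $|\xi_t-\xi_s|\le|\xi_s|/2$ on $W$. Otherwise both trajectories start in some $3Q$ and stay inside $5Q$, so \eqref{ratio} holds for $P\xi$. In both cases $|\xi_t|+\delta$ changes on $W$ by a factor bounded in terms of $L$ and the list of matrices. Multiplying over the $T/\Delta$ intervals gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Use Remark \ref{rem}(iii) and Proposition \ref{global} with $Z=0$ and $\delta=1/k$. Then apply Lemma \ref{limit} to the resulting sets.

(ii) Regard the two families as one regular family on $E\times\{1,2\}$, and apply (i) to the labels $(x,1)$ and $(x,2)$.

(iii) Fix $\ee$, and let $\tau^k$ be given by Remark \ref{rem}(iii). The process $X^k$ satisfies \eqref{adm1} with
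$$Z^k_t=\int_0^t(\sigma^k-\sigma)_u(X^k_u)\,\d B_u+\int_0^t(b^k-b)_u(X^k_u)\,\d u.$$
By Remark \ref{rem}(ii), $\sup_t|Z^k_t|\to0$ in measure. Stop also when $|Z^k|$ reaches $\eta$, and apply Proposition \ref{global} to $X^k$ and $X^l$ together, on $E\times\{1,2\}$. We get
$$\limsup_{k,l\to\infty}\bP\big(\sup_t|X^k_t-X^l_t|>K\delta\big)\le C\ee$$
for all small $\delta$. Hence $X^k$ converges in measure to a continuous adapted process $X$.

Let $G_k$ be the sets of Definition \ref{def}, and let $\theta$ be a weak limit point of $\ch_{G_k}$ in $L^2(\bP)$. Testing with functions $\ch_O(\omega)\varphi(z)$, $\varphi\in C_c$, gives $(X_t)_\#(\theta\m)\le\Lambda\,\d z$. Also $\sup_t|X_t|\le\Lambda$ a.e.\ on $\{\theta>0\}$. So $X$ has the regularity property with $G=\{\theta>1/2\}$ and constants $2\ee$, $2\Lambda$.

If $\tilde\sigma,\tilde b$ are spatial mollifications of $\sigma,b$, then $\int_0^T(|\tilde\sigma(X^k)-\tilde\sigma(X)|^2+|\tilde b(X^k)-\tilde b(X)|)\,\d t\to0$ in measure, by dominated convergence. With Remark \ref{rem}(ii) this gives
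$$\int_0^T\big(|\sigma^k(X^k)-\sigma(X)|^2+|b^k(X^k)-b(X)|\big)\d t\to0\quad\mbox{in measure}.$$
Therefore $X$ solves the equation.
\end{proof}

\section{Existence of regular flows}

Existence requires a condition that prevents concentration. Put $\bar\sigma=\sigma/(1+|z|)$, $\bar b=b/(1+|z|)$ and
\begin{gather*}
\Theta_1=\div\,\sigma+\sigma^*\nabla\lambda,\\
\Theta_2=\tr\nabla b+b\cdot\nabla\lambda+\frac12\tr(\sigma\sigma^*\nabla^2\lambda)-\frac12\sum_{i,j,l}\partial_i\sigma^{jl}\,\partial_j\sigma^{il}.
\end{gather*}
With $\phi=|\Theta_1|^2+\Theta_2^-$, define
$$\mathcal N(\sigma,b)=\inf\Big\{c>0:\int e^{\phi/c}\,\d\mu\le2\Big\}+\int\big(|\bar b|+|\bar\sigma|^2\big)\d\mu.$$
Our assumption is
\begin{itemize}
\item[(C2)] almost surely, $\tr D^sb_t\ge0$ for a.e.\ $t$, and $\int_0^T\mathcal N(\sigma_t,b_t)\,\d t<\infty$.
\end{itemize}
For Sobolev coefficients, $\phi\le[\div\,b]^-+C(|\bar b|+|\bar\sigma|^2+|\nabla\sigma|^2)$. So the hypotheses of \cite[Theorem 2.3]{Luo} imply (C1) and (C2). In (C2), however, $|\nabla\sigma|^2$ need not be exponentially integrable.

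\begin{theorem}\label{exist}
Under {\rm(C1)} and {\rm(C2)}, equation \eqref{SDE} has a unique regular flow. The flows of a sequence of such equations are uniformly regular if the integrals in {\rm(C2)} are bounded in probability.
\end{theorem}

\begin{proof}
Let $\psi_k$ be a smooth cut-off equal to $1$ on $B(k)$. Put $\sigma^k=(\psi_k\sigma)*\chi_{1/k}$ and $b^k=(\psi_kb)*\chi_{1/k}$. These coefficients generate a flow of diffeomorphisms $X^k$ \cite[Theorem 4.6.5]{Ku}. By Theorem \ref{main} it suffices to show that $(X^k)$ is uniformly regular.

It\^o's formula for $\lambda(X^k_t)+\log\det\nabla X^k_t$ gives
\begin{equation}\label{liou}
\int f(X^k_t)e^{-h_t}\,\d\mu=\int f\,\d\mu,\qquad h_t=-\int_0^t\Theta^k_1(X^k_u)\,\d B_u-\int_0^t\Theta^k_2(X_u^k)\,\d u.
\end{equation}
Fix $\ee$. Choose a stopping time $\zeta$ on $\Omega$, with $\P(\zeta\le T)\le2\ee$, such that up to time $\zeta$ the integrals in (C1) are bounded by constants depending on $R$, and $\int c_t\,\d t\le a_0$. Here $c_t=1+\mathcal N(\sigma_t,b_t)$. Given $N$ and $R$, let
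$$\tau=\zeta\wedge\inf\{t:h_t\ge N\mbox{ or }|X^k_t|\ge R\}.$$
By \eqref{liou}, $(X^k_t)_\#(\ch_{\{t<\tau\}}\mu)\le e^N\mu$. The singular part of the divergence only increases $\Theta_2^k$. Hence $(\phi^k-\phi)^+\to0$ in $L^1(\Omega\times[0,\zeta\wedge T]\times B(R))$. Below, $o(1)$ refers to $k\to\infty$ with $N,R$ fixed.

Let $T_a=T\wedge\inf\{t:\int_0^tc_u\,\d u\ge a\}$ and $y(a)=\bE\sup_{t\le T_a\wedge\tau}h_t\in[0,N]$. We use the Burkholder--Davis--Gundy inequality, then the inequality $v\le h+e^{v-h}$ with $v=\phi/c_t$, and then \eqref{liou}:
\begin{align*}
y(a)&\le C+o(1)+C\,\bE\int_0^{T_a\wedge\tau}\phi_t(X^k_t)\,\d t\\
&\le C+o(1)+C\,\bE\int_0^{T_a\wedge\tau}c_t\big(h_t+e^{\phi_t(X_t^k)/c_t-h_t}\big)\d t\\
&\le C+o(1)+C\int_0^a(y(a')+2)\,\d a'.
\end{align*}
By Gronwall's lemma, $\limsup_ky(a_0)\le C_1$, where $C_1$ depends only on $a_0$. Next, It\^o's formula gives
\begin{align*}
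\bE\sup_{t\le\tau\wedge T}\log\frac{1+|X^k_t|^2}{1+|x|^2}&\le C+C\,\bE\int_0^{\tau\wedge T}\big(|\bar b^k|+|\bar\sigma^k|^2\big)(X^k_t)\,\d t\\
&\le C+Ce^Na_0+o(1).
\end{align*}
Choose first $N$ and then $R$ large, depending only on $\ee$, $a_0$ and $\mu$. Then $\bP(\tau\le T)\le3\ee$ for large $k$, which is uniform regularity. The proof of Theorem \ref{main}(iii) passes these constants to the limit up to a factor $2$. This gives the last assertion.
\end{proof}

\section{SDE with partially BV coefficients}

We turn to \eqref{tri} on $\R^{n_1}\times\R^{n_2}$, with deterministic coefficients. Let $\mu_1,\mu_2$ be reference measures as above and $\mu=\mu_1\times\mu_2$. The notion of regular flow is unaffected by this change of $\mu$. We assume:
\begin{itemize}
\item[(H1)] $\sigma_1\in W^{1,2}_{loc}$ and $b_1\in BV_{loc}$;
\item[(H2)] $\tr D^sb_1\ge0$ and $\mathcal N(\sigma_1,b_1)<\infty$;
\item[(H3)] $\sigma_2\in L^2_{x_1,loc}(W^{1,2}_{x_2,loc})$ and $b_2\in L^1_{x_1,loc}(BV_{x_2,loc})$;
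\item[(H4)] $\tr D^s_{x_2}b_2(x_1,\cdot)\ge0$ for a.e.\ $x_1$, and $x_1\mapsto\mathcal N\big(\sigma_2(x_1,\cdot),b_2(x_1,\cdot)\big)$ is locally integrable.
\end{itemize}

\begin{theorem}\label{triangular}
Under {\rm(H1)--(H4)}, system \eqref{tri} has a unique regular flow on every interval $[0,T]$. Outside sets of arbitrarily small measure, $X_{2,t}$ is bi-Lipschitz in $x_2$, uniformly in $t$.

Consider also a sequence of systems satisfying {\rm(H1)--(H4)}, for which the quantities $\mathcal N$ in {\rm(H2)} and {\rm(H4)} are bounded in $\R$ and in $L^1_{loc}$ respectively. If $\sigma_i^k\to\sigma_i$ in $L^2_{loc}$ and $b_i^k\to b_i$ in $L^1_{loc}$ for $i=1,2$, then the flows converge in measure, uniformly in $t$.
\end{theorem}

\begin{proof}
\emph{Existence.} Theorem \ref{exist} gives the flow $X_1$. Take $\Omega'=\Omega\times\R^{n_1}$, with the measure $\P\times\mu_1$, as a new probability space. On it, $\sigma_2(X_{1,t},\cdot)$ and $b_2(X_{1,t},\cdot)$ are predictable coefficients. They satisfy (C1) and (C2) by Remark \ref{rem}(ii). Theorems \ref{exist} and \ref{main}(i) give a regular flow $X_2$ over $\Omega'$ with the stated Lipschitz property. Integrating first in $x_2$ and then in $x_1$ shows that $(X_1,X_2)$ is regular.

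\emph{Uniqueness.} Let $(Y_1,Y_2)$ be a regular flow, with $G$ and $\Lambda$ as in Definition \ref{def}. Since $Y_2$ is bounded on $G$, $Y_1$ is a regular family with labels in $\R^{n_1+n_2}$. Hence $Y_1=X_1$. Let $G_1$ and $K$ be given by Theorem \ref{main}(i) for $X_1$. The map $(x_1,z_2)\mapsto(X_{1,t}(x_1),z_2)$ increases the measure of subsets of $G_1(\omega)\times\R^{n_2}$ by a factor at most $K^{n_1}$. So the image of $\ch_{G\cap G_1}\mu$ under $(x_1,Y_{2,t})$ has density at most $\Lambda K^{n_1}$. As $x_1$ is bounded on $G$, this shows that $Y_2$ is regular over $\Omega'$. Hence $Y_2=X_2$.

\emph{Stability.} The flows $X_1^k$ are uniformly regular and converge to $X_1$. Approximate $x_1\mapsto\sigma_2(x_1,\cdot)\in L^2(B(R))$ by continuous functions and use Remark \ref{rem}(ii). This gives
$$\int_0^T\|\sigma^k_2(X^k_{1,t},\cdot)-\sigma_2(X_{1,t},\cdot)\|^2_{L^2(B(R))}\,\d t\to0\quad\mbox{in probability on }\Omega'.$$
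The same holds for $b_2$ in $L^1$. The integrals in (C2) for the second equations are bounded in probability, so $(X_2^k)$ is uniformly regular over $\Omega'$. Theorem \ref{main}(iii) completes the proof.
\end{proof}

\begin{remark}
The hypotheses of \cite[Section 4]{Luo} imply (H1)--(H4), since $\int e^{\phi/c}\d\mu\le(\int e^{p\phi}\d\mu)^{1/(cp)}$ for $cp\ge1$. The flow constructed there is the same as ours. Indeed, the local maximal functions of $\nabla_{x_i}b_i$, and the squares of those of $\nabla_{x_i}\sigma_i$, are integrable in time along both flows. So the usual stochastic Gronwall argument applies, first to $X_1$ and then to $X_2$.

Note that (H4) asks for no exponential integrability in $x_1$. For instance, $\sigma_2=\nabla\sigma_1(x_1)x_2$ and $b_2=\nabla b_1(x_1)x_2$ always satisfy it.
\end{remark}

\section{Approximate differentiability of the stochastic flow}

We return to \eqref{SDE}. If $X$ is a regular flow, Remark \ref{rem}(ii) shows that the linear equation
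$$\d J_t=\nabla\sigma_t(X_t)J_t\,\d B_t+\nabla b_t(X_t)J_t\,\d t,\quad J_0=\mathrm{Id},$$
has a unique solution, which is continuous and invertible. The next theorem answers the question in \cite{Luo} and contains \cite[Theorem 5.2]{Luo}.

\begin{theorem}\label{diff}
Assume {\rm(C1)}, and let $X$ be a regular flow.
\begin{itemize}
\item[\rm(i)] Almost surely, for every $t$, the map $X_t$ is approximately differentiable a.e., with invertible differential.
\item[\rm(ii)] If $D^sb=0$, then for $\bP$-a.e.\ $(\omega,x)$,
$$\operatorname*{ap\,lim}_{y\to x}\ \sup_{t\le T}\frac{|X_t(y)-X_t(x)-J_t(x)(y-x)|}{|y-x|}=0.$$
\end{itemize}
\end{theorem}

\begin{proof}
Let $G$ be a set of measure close to $1$ on which both Definition \ref{def} and Theorem \ref{main}(i) hold. Assertion (i) follows from Rademacher's theorem, applied to a Lipschitz extension of $X_t|_{G(\omega)}$.

For (ii), fix $e\in\R^n$ and put $\xi^h=h^{-1}(X(x+he)-X(x))$. Define $\alpha^h$ and $\beta^h$ by
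$$\d\xi^h=\big(\nabla\sigma(X)\xi^h+\alpha^h\big)\d B+\big(\nabla b(X)\xi^h+\beta^h\big)\d t,$$
where these are the remainders in the first order expansions of $\sigma$ and $b$. We claim that $\int_0^T(|\alpha^h|^2+|\beta^h|)\,\d t\to0$ in measure as $h\downarrow0$.

It suffices to work on the set where $x$ and $x+he$ both belong to $G(\omega)$. There $|\xi^h|\le K'=K|e|$. Write $b=\tilde b+f$, with $\tilde b$ a spatial mollification. The contribution of $\tilde b$ to $\beta^h$ tends to $0$ by Taylor's formula. By Lemma \ref{BV}(i), that of $f$ is at most
$$Ch^{-1}\big(I_{2K'h}|\nabla f|(X_t(x))+I_{2K'h}|\nabla f|(X_t(x+he))\big)+K'|\nabla f|(X_t(x)).$$
For small $h$, its integral in $(t,x)$ is at most $CK'\Lambda\int_0^T\|\nabla f_t\|_{L^1(B(\Lambda+1))}\d t$, which can be made arbitrarily small. The same argument in $L^2$ applies to $\sigma$, and the claim follows. By variation of constants,
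$$\xi^h_t-J_te=J_t\int_0^tJ_u^{-1}\Big[\alpha^h_u\,\d B_u+\Big(\beta^h_u-\sum_l\nabla\sigma_u^{\cdot l}(X_u)\,\alpha_u^{h,\cdot l}\Big)\d u\Big].$$
Hence $\sup_t|\xi_t^h-J_te|\to0$ in measure.

Let $(t_j)$ be dense in $[0,T]$, and let $f_j$ be a $CK$-Lipschitz extension of $X_{t_j}|_{G(\omega)}$. Taking a sequence $h\downarrow0$ along which the above convergence holds a.e., we see that, almost surely, $\nabla f_j=J_{t_j}$ a.e.\ on $G(\omega)$ for all $j$. With $\rho=2|y-x|$, Morrey's inequality gives
$$\sup_j\frac{|f_j(y)-f_j(x)-J_{t_j}(x)(y-x)|}{|y-x|}\le C\Big(\rho^{-n}\int_{B(x,\rho)}\sup_j|\nabla f_j-J_{t_j}(x)|^{2n}\Big)^{1/(2n)}.$$
The integrand is bounded, and it equals $\sup_t|J_t-J_t(x)|^{2n}$ a.e.\ on $G(\omega)$. So the right side tends to $0$ if $x$ is a density point of $G(\omega)$ at which the path-valued map $J$ is approximately continuous. This holds for a.e.\ $x\in G(\omega)$.
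\end{proof}

With more integrability, Lemma \ref{key} gives a quantitative estimate of the same form as the deterministic one in \cite{CDL}. Only the expected density needs to be bounded.

\begin{theorem}\label{quant}
Let $\Omega$ be the Wiener space. Let $\sigma,b$ be deterministic and satisfy {\rm(C1)} with $D^sb=0$, and put $H=|\nabla b|+|\nabla\sigma|^2$. Let $X$ be a family of solutions with $\E[(X_t)_\#\m]\le\Lambda\,\d z$ for all $t$. For each $q\in[1,\infty)$ there is a measurable $g:\Omega\times E\to[0,\infty]$ such that, whenever $g(\omega,x)+g(\omega,y)<\infty$,
$$\tfrac1{12}\,e^{-g(\omega,x)-g(\omega,y)}\,|\xi_0|\le|\xi_t|\le12\,e^{g(\omega,x)+g(\omega,y)}\,|\xi_0|\quad\mbox{for all }t\le T,$$
and, with $C=C(n,m,q)$,
\begin{align*}
\|g\|_{L^q(\bP)}&\le C\Lambda^{1/q}\int_0^T\|H_t\|_{L^q(\R^n)}\,\d t&&\mbox{if }q>1,\\
\|g\|_{L^1(\bP)}&\le C\Lambda\int_0^T\!\!\int_{\R^n}H\log(2+TH)\,\d z\,\d t&&\mbox{if }q=1.
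\end{align*}
\end{theorem}

\begin{proof}
Take $\gamma=q+1$. On a dyadic interval $W=[s,s+\Delta]$, use Lemma \ref{key} with sign $+$, $L=2$, $\pi=\beta=Z=0$ and $\tau=\infty$. In this case its proof uses \eqref{adm2} pathwise only at time $s$. At later times \eqref{adm2} is used only in expectation, against functions of the coefficients. To obtain the pathwise bound at time $s$, regard the Brownian path up to time $s$ as part of the label.

Letting $\delta\to0$ by Lemma \ref{limit}, we get a set $G_W$ such that $|\xi_s|/12\le|\xi_t|\le12|\xi_s|$ on $W$ for labels in $G_W(\omega)$, and
$$\bP(G_W^c)\le C\Lambda\int_W\!\int_{\R^n}\Phi_\Delta(H)\,\d z\,\d t.$$
Let $N_j=\sum_{|W|=2^{-j}T}\ch_{G_W^c}$ and $N=\sum_{j\ge0}N_j$. Given $x$ and $y$, start from $[0,T]$ and keep halving every interval which is bad for $x$ or for $y$. This ends with a partition into at most $1+N(x)+N(y)$ intervals that are good for both. So $g=N\log12$ satisfies the pointwise inequalities.

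Since $N_j\le2^j$, we have $N^q\le q\sum_j2^{(j+1)(q-1)}N_j$. Therefore
$$\bE N^q\le C\Lambda\int_0^T\!\!\int_{\R^n}\sum_{j\ge0}2^{j(q-1)}\min\big(H,(2^{-j}T)^{\gamma-1}H^\gamma\big)\,\d z\,\d t.$$
Splitting at $2^j=TH$, we see that the sum is at most $CH\log(2+TH)$ if $q=1$, and at most $CT^{q-1}H^q$ if $q>1$.

For $q>1$ we first make a deterministic time change. We may assume $0<T_0:=\int_0^T\|H_t\|_{L^q}\d t<\infty$. The new clock $\int_0^t(\|H_u\|_{L^q}+T_0/T)\,\d u$ gives an equation of the same type on $[0,2T_0]$, for which $\|H_t\|_{L^q}\le1$. Thus $\bE N^q\le C\Lambda T_0^q$.
\end{proof}

\begin{remark}
The first bound should not be expected for $q=1$, even if $\sigma=0$. On the torus it would imply Bressan's mixing conjecture, by the argument of \cite[Theorem 6.2]{CDL}, and that conjecture is disproved in \cite{BC}. We do not know whether the logarithm is needed for the term $|\nabla\sigma|^2$. Nor have we derived an equation for the differential when $D^sb\ne0$.
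\end{remark}

\begin{example}\label{example}
The exponent $2$ in (C1) is optimal. Let $f\in L^2(\R)\setminus W^{1,2}(\R)$ have compact support in $(0,1)$; it may belong to $W^{1,p}$ for all $p<2$. The system $\d X^1=\d t$, $\d X^2=f(X^1)\,\d B$ has the measure-preserving flow
$$X_t(x)=\Big(x^1+t,\ x^2+\int_0^tf(x^1+u)\,\d B_u\Big).$$
For $-1<x^1<0$ and small $h$, the second component of $h^{-1}(X_2(x+he_1)-X_2(x))$, taken at time $t=2$, is a centred Gaussian variable. Its variance $h^{-2}\|f(\cdot+h)-f\|_{L^2}^2$ tends to infinity. So the difference quotients tend to infinity in measure. Almost surely, the flow at time $2$ is therefore not Lipschitz on any subset of this strip of positive measure, and it is approximately differentiable at almost no point of the strip.
\end{example}

\section{Appendix}

Fix $\gamma\ge2$. Let $\Phi(a)=a^\gamma$ on $[0,1]$ and $\Phi(a)=\gamma a-\gamma+1$ on $[1,\infty)$, and put $\Phi_\Delta(a)=\Phi(\Delta a)/\Delta$. This function is convex and comparable to $\min(a,\Delta^{\gamma-1}a^\gamma)$. It satisfies $a\Phi_\Delta'(a)\le\gamma\Phi_\Delta(a)$, hence $\Phi_\Delta(ca)\le c^\gamma\Phi_\Delta(a)$ for $c\ge1$.

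\begin{lemma}\label{Ito}
Let $Y_t=\int_s^t\alpha_u\,\d B_u+\int_s^t\beta_u\,\d u$ on $W=[s,s+\Delta]$, and let $H=|\alpha|^2+|\beta|$. For every $\eta>0$,
$$\P\big(\sup_W|Y|>\eta\big)+\E\big(\sup_W|Y|-\eta\big)^+\le C_\eta\,\E\int_W\Phi_\Delta(H_t)\,\d t.$$
\end{lemma}

\begin{proof}
Let $Y^1$ be the part of $Y$ coming from $\{H\le1/\Delta\}$. Let $Y^2$ and $Y^3$ be the martingale and drift parts of the rest. Since $\int_WH\ch_{\{H\le1/\Delta\}}\d t\le1$, the Burkholder--Davis--Gundy and H\"older inequalities give
$$\E\sup_W|Y^1|^{2\gamma}\le C\Delta^{\gamma-1}\E\int_WH^\gamma\ch_{\{H\le1/\Delta\}}\,\d t.$$
Moreover $\E\sup_W|Y^2|^2+\E\sup_W|Y^3|\le C\,\E\int_WH\ch_{\{H>1/\Delta\}}\,\d t$. Finally, for $a_i\ge0$ we have $(a_1+a_2+a_3-\eta/2)^+\le C_\eta(a_1^{2\gamma}+a_2^2+a_3)$, which bounds both terms on the left.
\end{proof}

For a nonnegative measure $\nu$, or a nonnegative function, put
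$$M\nu(p)=\sup_{\rho>0}\frac{\nu(B(p,\rho))}{|B(\rho)|},\qquad I_\rho\nu(p)=\int_{B(p,\rho)}|w-p|^{1-n}\,\nu(\d w).$$
Then $I_\rho\nu\le C\rho M\nu$, and $\rho^{-1}I_\rho\nu$ is a dimensional multiple of the convolution of $\nu$ with a probability density. We use the weak-type inequalities
\begin{equation}\label{weak}
|\{M\nu>a\}|\le\frac Ca\|\nu\|,\qquad|\{Mg>2a\}|\le\frac Ca\int(g-a)^+\,\d z.
\end{equation}
By the second one and the layer-cake formula,
\begin{equation}\label{orlicz}
\int\Phi_\Delta\big((Mg)^2\big)\,\d z\le C\int g(z)\int_0^{2g(z)}\Phi'_\Delta(a^2)\,\d a\,\d z\le C\int\Phi_\Delta(g^2)\,\d z.
\end{equation}

\begin{lemma}\label{BV}
Let $f\in BV_{loc}(\R^n)$, and let $f_D$ denote its mean on a ball $D$. In {\rm(i)} and {\rm(iii)}, $p$ and $q$ are Lebesgue points of $f$.
\begin{itemize}
\item[\rm(i)] We have $\rho^{-n}\int_{B(p,\rho)}|f-f(p)|\le CI_{2\rho}|Df|(p)$. Hence, if $|p-q|\le\rho$,
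$$|f(p)-f(q)|\le C\big(I_{2\rho}|Df|(p)+I_{2\rho}|Df|(q)\big).$$
\item[\rm(ii)] For all $p,q$, $\ |f_{B(p,\rho)}-f_{B(q,\rho)}|\le C\rho^{1-n}|Df|\big([p,q]+B(2\rho)\big)$.
\item[\rm(iii)] Suppose that $Df=\pi e_1+\beta$ with $\pi\ge0$. If a ball $D\subset B(p,\rho)$ of radius $\theta\rho$ lies in the half-space $\{\pm(p^1-w^1)\ge0\}$, then $\pm(f(p)-f_D)\ge-C_\theta I_{2\rho}|\beta|(p)$. Hence, if $|p-q|\le\rho$ and $p^1-q^1\ge2\theta\rho$,
$$f(p)-f(q)\ge-C_\theta\big(I_{2\rho}|\beta|(p)+I_{2\rho}|\beta|(q)\big).$$
\end{itemize}
\end{lemma}

\begin{proof}
By mollification we may take $f$ smooth, since $|\cdot|^{1-n}*\chi_\delta\le C|\cdot|^{1-n}$. Integration along the segments from $p$ to the points of $D$ gives
$$f(p)-f_D=\int k(w)\,(p-w)\cdot\nabla f(w)\,\d w,\qquad0\le k(w)\le C_\theta|p-w|^{-n},$$
where $k$ is supported in the convex hull of $D\cup\{p\}$. In (iii) the contribution of $\pi$ has the favourable sign. For the last inequality, centre $D$ at $(p+q)/2$. The same computation with absolute values gives (i). For (ii), move the ball along $[p,q]$ and note that each point is covered during a displacement of length at most $2\rho$.
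\end{proof}

The next result is Solyanik's estimate for the strong maximal function \cite{So}; see also \cite{HP}.

\begin{lemma}\label{Sol}
Let $U\subset\R^n$ have finite measure and be a union of open boxes $\mathsf R$ with sides parallel to the axes. If a measurable $U_0\subset U$ satisfies $|\mathsf R\setminus U_0|\le\eta|\mathsf R|$ for each of these boxes, then $|U\setminus U_0|\le C_n\eta^{1/n}|U|$.
\end{lemma}

\begin{lemma}\label{limit}
If $\limsup_k\bP(G_k^c)\le\ee$, there is a measurable $G$ with $\bP(G^c)\le2\ee$ such that any two points of $G$ lie together in infinitely many of the sets $G_k$.
\end{lemma}

\begin{proof}
By weak compactness in $L^2$ and Mazur's lemma, there are convex combinations $\theta_j$ of $\{\ch_{G_k}:k\ge j\}$ which converge a.e.\ to some $\theta$ with $\bE(1-\theta)\le\ee$. Let $G$ be the set where the limit exists and exceeds $1/2$. If $\theta_j>1/2$ at two points, then some $G_k$ with $k\ge j$ contains both.
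\end{proof}

\end{document}
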